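# Lower Bounds for Small Matrix Multiplication Formats over Arbitrary Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a bilinear algorithm for multiplying two $3\times3$ matrices needs at least $21$ multiplications over every field. The best bound valid for all fields was Bläser's $19$ (2003); larger bounds were known over $\mathbb F_2$, by computer. The same method gives $25$ for the format $\langle3,3,4\rangle$ and $30$ for $\langle3,4,4\rangle$ over every field, and $31$ for $\langle3,4,4\rangle$ over $\mathbb F_2$. The method studies the rank-one inputs on which many terms of a decomposition vanish. It involves no computer search.

## 1 Introduction

The product of an $l\times m$ and an $m\times n$ matrix is encoded by the trilinear form $\operatorname{tr}(XYZ)$, denoted $\langle l,m,n\rangle$. Its *rank* $\mathbf R_{\mathbb F}(\langle l,m,n\rangle)$ is the least number of products of three linear forms, one in each argument, that sum to it. This is also the number of multiplications in an optimal bilinear algorithm. The rank does not depend on the order of $l,m,n$. It may depend on the field, but cannot grow when the field is extended.

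### 1.1 Lower bounds for matrix multiplication

The rank of $\langle2,2,2\rangle$ is $7$ [13, 19, 6], and other formats containing a $2$ are now well understood. Over every field, Shitov [11] proved $\mathbf R(\langle2,2,m\rangle)\ge7m/2$. J. Yang [20] proved $\mathbf R(\langle3,2,m\rangle)\ge 24m/5$, and this was sharpened in [16, 20]. Hence, over every field,
$$\mathbf R(\langle2,2,3\rangle)\ge11,\quad \mathbf R(\langle2,2,4\rangle)\ge14,\quad \mathbf R(\langle2,3,3\rangle)\ge15,\quad \mathbf R(\langle2,3,4\rangle)\ge20.\tag{1}$$
The first three bounds were obtained earlier by Alekseyev [2], Alekseev and Smirnov [3], and Burichenko [5].

For the next formats, Bläser [4] proved $\mathbf R(\langle3,3,3\rangle)\ge19$ and $\mathbf R(\langle3,3,4\rangle)\ge24$ over every field. J. Yang's bound $\mathbf R(\langle4,2,4\rangle)\ge25$ gives $\mathbf R(\langle3,4,4\rangle)\ge29$ by substitution.

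Over $\mathbb F_2$, Wang [17] obtained $20$, $25$ and $29$ for these three formats by an automated search. The first bound then rose to $21$ [18, 21] and to $22$ [10]. Finally Tomar [15] proved
$$\mathbf R_{\mathbb F_2}(\langle3,3,3\rangle)=23,\tag{2}$$
matching Laderman's algorithm [8]. By substitution, (2) gives $26$ and $30$ for the other two formats over $\mathbb F_2$. These searches rely on the finiteness of the field, and they left the bound over $\mathbb Q$ and $\mathbb C$ at $19$.

### 1.2 Our contributions

Our main result extends Wang's three bounds to all fields and raises two of them.

**Theorem 1 (Arbitrary fields).** *Over every field $\mathbb F$,*
$$\mathbf R_{\mathbb F}(\langle3,3,3\rangle)\ge21,\qquad \mathbf R_{\mathbb F}(\langle3,3,4\rangle)\ge25,\qquad \mathbf R_{\mathbb F}(\langle3,4,4\rangle)\ge30 .$$

Over $\mathbb F_2$ itself, these bounds do not exceed what (2) implies. For the largest format we improve on that as well.

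**Theorem 2 (The binary field).** $\mathbf R_{\mathbb F_2}(\langle3,4,4\rangle)\ge31$.

| format | prev. LB, all fields | **our LB, all fields** | prev. LB, $\mathbb F_2$ | **our LB, $\mathbb F_2$** | UB |
|---|---|---|---|---|---|
| $\langle3,3,3\rangle$ | 19 [4] | **21** | 23 [15] | – | 23 [8] |
| $\langle3,3,4\rangle$ | 24 [4] | **25** | 26, from [15] | – | 29 [12] |
| $\langle3,4,4\rangle$ | 29, from [20] | **30** | 30, from [15] | **31** | 38 [12] |

*Table 1: The four new lower bounds.*

Theorem 1 uses only (1) and textbook algebraic geometry. Theorem 2 also uses (2). Since the border rank of $\langle3,3,3\rangle$ over $\mathbb C$ is at most $20$ [12], Theorem 1 shows that its rank and border rank differ.

The proof combines three known techniques.

- The dimension count is Sylvester's rank inequality. We apply it at inputs chosen to kill terms, in the tradition of Alder and Strassen [1] and Bläser [4].
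- Substitution goes back to Pan [9]. We use it with bounds for restricted tensors, as in [6, 17].
- The commutation argument descends from Strassen [14]. The form closest to ours is that of Shitov, J. Yang, and Tsyganov et al. [11, 20, 16], who apply it at a generic rank-one matrix, on which no term vanishes.

We instead apply commutation at rank-one matrices on which as many terms as possible vanish. The obstacle is that two inputs may then have no nonvanishing term in common. The new ingredients are the analysis of such pairs, and a parity argument for decompositions that have none.

The rank of $\langle3,3,3\rangle$ over $\mathbb C$ remains open in $\{21,22,23\}$. Only the value $21$ would give a recursion faster than Strassen's.

Section 2 treats a toy example. Section 3 fixes the language, and Section 4 develops the techniques. Section 5 contains the parity argument. Section 6 handles $\langle3,3,3\rangle$, and Section 7 the two larger formats.

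## 2 A toy example: $\mathbf R(\langle2,2,2\rangle)\ge7$

Suppose that $\operatorname{tr}(XYZ)=\sum_{i=1}^6u_i(X)v_i(Y)w_i(Z)$ for $2\times2$ matrices. Choose a rank-one matrix $X=x\varphi$ on which the largest possible number $z$ of the $u_i$ vanish. On the other $6-z$ terms, let the $v_i$ have rank $4-b$ and the $w_i$ rank $4-c$. By symmetry assume $b\ge c$.

**Counting.** These $6-z$ terms give the bilinear form $(Y,Z)\mapsto\operatorname{tr}(XYZ)$, which has rank $2$. Sylvester's inequality reads $2\ge(4-b)+(4-c)-(6-z)$. Hence $z\le2b$.

**Substitution.** A $b$-dimensional space of matrices $Y$ vanishes on those $6-z$ terms, and it satisfies $\varphi Y=0$. The tensor restricted to this space has rank $2b$ and is computed by the remaining $z$ terms. It ignores the first inputs $x'\varphi$. By maximality of $z$, one of the $z$ forms $u_i$ is nonzero on these inputs, so substitution removes that term. Hence $z\ge2b+1$, a contradiction.

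For $3\times3$ matrices and $20$ terms, the same two inequalities leave some borderline cases. Most of the paper is devoted to excluding them.

## 3 Supports and partners

Except in Section 7.3, $\mathbb F$ is algebraically closed; this suffices for Theorem 1. Put $A=\mathbb F^{l\times m}$, $B=\mathbb F^{m\times n}$, $C=\mathbb F^{n\times l}$, and fix a decomposition into nonzero terms,
$$\operatorname{tr}(XYZ)=\sum_{i\in\Omega}u_i(X)v_i(Y)w_i(Z),\qquad|\Omega|=r.$$
We may increase $r$ by splitting a term into two multiples of itself. Cyclic shifts and transposition permute the roles of $A,B,C$, and we use the resulting *mirror images* of each statement freely.

Write $u(X)=(u_i(X))_i\in\mathbb F^\Omega$, and likewise $v(Y)$. Products of such vectors are coordinatewise. The $w_i$ define a linear map $W\colon\mathbb F^\Omega\to\mathbb F^{l\times n}$ with
$$W(u(X)v(Y))=XY.$$

The *support* $\operatorname{supp}X$ is the set of terms $i$ with $u_i(X)\ne0$. Its size is the *weight* $|X|$. The other terms are the *zeros* of $X$, and $z(X)=r-|X|$ counts them. The support of a subspace is the union of the supports of its elements.

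Two nonzero matrices from different spaces are *partners* if their supports are disjoint. For $X\in A$, let $B(X)$ and $C(X)$ be the subspaces formed by its partners and $0$. Unless stated otherwise, $b$ and $c$ denote their dimensions. If $X=x\varphi$ has rank one, with $x$ a column and $\varphi$ a row, then
$$B(X)\subseteq\{Y:\varphi Y=0\},\qquad C(X)\subseteq\{Z:Zx=0\},$$
because partners multiply to zero.

A *$p\times q$ block* is the space of all matrices with columns in a given $p$-dimensional space and rows in a given $q$-dimensional space. The two *rulings* through $x\varphi$ are $\mathbb F^l\varphi$ and $x\mathbb F^{1\times m}$. A *plane* is a two-dimensional subspace.

A rank-one matrix is *minimal* if no rank-one matrix of the same space has a strictly smaller support. The support of any rank-one matrix contains the support of a minimal one, which inherits all its zeros and partners.

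**Lemma 1 (Minimal matrices).** *Let $X$ be minimal.*

*(a) If $N$ is a ruling through $X$, the forms $u_i$ at the zeros of $X$ have rank $\dim N-1$ on $N$.*

*(b) Up to scalars, only finitely many rank-one matrices are supported within $\operatorname{supp}X$. In particular there are finitely many minimal matrices up to scalars.*

*Proof.* (a) Otherwise a plane in $N$ is supported within $\operatorname{supp}X$, and some nonzero element of it has one more zero. (b) These matrices form a projective variety that misses the hyperplane $u_i=0$, for $i\in\operatorname{supp}X$. ∎

## 4 Three lower-bound techniques

### 4.1 Counting

For $X=x\varphi$, let $K(X)$ be the space of vectors in $\ker W$ that vanish at the zeros of $X$. It contains
$$H(X)=\{u(X)v(Y):\varphi Y=0\}.$$

**Lemma 2 (Counting).** *The codimension of $H(X)$ in $K(X)$ is*
$$\sigma(X)=|X|+b+c-(l+m-1)n .$$
*In particular $\sigma(X)\ge0$.*

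*Proof.* The $w_i$ with $i\in\operatorname{supp}X$ have rank $ln-c$, so $\dim K(X)=|X|-ln+c$. Also $\dim H(X)=(m-1)n-b$. ∎

### 4.2 Substitution

For a subspace $\mathcal Y\subseteq B$, let $\mathbf R(\mathcal Y)$ be the rank of $\operatorname{tr}(XYZ)$ on $A\times\mathcal Y\times C$. We call $l$ the *multiplicity* of this restricted tensor. The *width* of $\mathcal Y$ is the dimension of the span of all its rows. Flattening shows that $\mathbf R(\mathcal Y)$ is at least $l$ times the width, and at least $l$ times the dimension of the span of the columns.

**Lemma 3 (Substitution).** *Let $I$ be a set of terms that computes the tensor restricted to $\mathcal Y$. Let $N\subseteq A$ and $N'\subseteq C$ satisfy $N\mathcal Y=0$ and $\mathcal YN'=0$. Suppose that $J,J'\subseteq I$ are disjoint, that $(u_j)_{j\in J}$ are independent on $N$, and that $(w_j)_{j\in J'}$ are independent on $N'$. Then the restricted tensor has a decomposition indexed by $I\setminus(J\cup J')$, with the same $v_i$.*

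*Proof.* Choose a linear map $\pi\colon A\to N$ with $u_j(X-\pi X)=0$ for all $j\in J$. Replacing $X$ by $X-\pi X$ preserves the restricted tensor and kills the terms in $J$. It changes no $v_i$ or $w_i$. Now do the same with $Z$. ∎

We record four standard facts.

- **(S1)** If $\mathcal Yh\neq0$ for a column $h$, then $\mathbf R(\mathcal Y)\ge l+\mathbf R(\{Y\in\mathcal Y:Yh=0\})$. Apply Lemma 3 with $N'=h\mathbb F^{1\times l}$ to an optimal decomposition for $\mathcal Y$.
- **(S2)** If $\mathcal Y\ne0$, then $\mathbf R(\mathcal Y)\ge1+\mathbf R(\mathcal Y')$ for some hyperplane $\mathcal Y'\subset\mathcal Y$. Take the kernel of one $v_i$.
- **(S3)** If $\mathcal Y$ has codimension $e$ in a block $\mathcal B$, then $\mathbf R(\mathcal Y)\ge\mathbf R(\mathcal B)-le$. Indeed, $e$ rank-one matrices span a complement, and each costs $l$ terms.
- **(S4)** If $X$ is minimal, then $z(X)\ge\mathbf R(B(X))+l-1$ and $z(X)\ge\mathbf R(C(X))+m-1$. Apply Lemmas 1(a) and 3 to the zeros of $X$ and the two rulings through $X$.

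### 4.3 Commutation

**Lemma 4 (Commutation).** *Suppose that $\xi\in\mathbb F^\Omega$ satisfies*
$$u(X')\xi=u(X_1)v(Y'),\qquad u(X'')\xi=u(X_1)v(Y'').$$
*If $u_i(X'')v_i(Y')=u_i(X')v_i(Y'')$ at every zero $i$ of $X_1$, then $X''Y'=X'Y''$.*

*Proof.* The vector $u(X'')v(Y')-u(X')v(Y'')$ is annihilated by $u(X_1)$, so it vanishes on $\operatorname{supp}X_1$. By hypothesis it vanishes elsewhere too. Apply $W$. ∎

The condition at the zeros is automatic when $X'$ and $X''$ vanish there.

**Lemma 5.** *Let $m=3$, let $N=\mathbb F^l\varphi$ be a ruling, and let $\mathcal Y\subseteq B$ satisfy $\varphi\mathcal Y=0$. Suppose that $Y_1=y\gamma\in\mathcal Y$ has $\operatorname{supp}Y_1=\operatorname{supp}\mathcal Y$ and*
$$\dim\mathcal Y-\dim(\mathcal Y\cap y\mathbb F^{1\times n})\ge\sigma(Y_1)+2 .$$
*Then for each $X\in N$ there is a subspace $\mathcal Y'\subseteq\mathcal Y$ of codimension at most $\sigma(Y_1)$ with $u(X)v(\mathcal Y')\subseteq u(N)v(Y_1)$.*

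*Proof.* For $Y\in\mathcal Y$ we have $u(X)v(Y)\in K(Y_1)$. Let $\mathcal Y'$ be the preimage of $H(Y_1)$. There is a linear map $\theta\colon\mathcal Y'\to A$ with $\theta(Y)y=0$ and $u(X)v(Y)=u(\theta(Y))v(Y_1)$. The mirror image of Lemma 4 gives $\theta(Y)Y'=\theta(Y')Y$ for $Y,Y'\in\mathcal Y'$.

Extend $y$ to a basis $y,y'$ of $\ker\varphi$, and write $Y=y\alpha(Y)+y'\beta(Y)$. The identity becomes
$$\theta(Y)y'\,\beta(Y')=\theta(Y')y'\,\beta(Y).$$
By hypothesis $\beta$ has rank at least $2$ on $\mathcal Y'$. Given $Y$, choose $Y'$ with $\beta(Y')\notin\mathbb F\beta(Y)$. Then $\theta(Y)y'=0$, so $\theta(Y)\in N$. ∎

### 4.4 Subspaces with two rows

**Lemma 6.** *Let $\mathcal Y$ be a $d$-dimensional subspace of a $2\times4$ block, with multiplicity $l\in\{3,4\}$. Then $\mathbf R(\mathcal Y)$ is at least the entry below.*

| $d$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|---|---|
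| $l=3$ | 3 | 6 | 9 | 11 | 13 | 15 | 17 | 20 |
| $l=4$ | 4 | 8 | 12 | 14 | 17 | 20 | 21 | 24 |

*Moreover:*

*(a) If $d=4$, then $\mathbf R(\mathcal Y)\ge4l$ unless $\mathcal Y$ is a $2\times2$ block.*

*(b) If $d=5$ and $\mathbf R(\mathcal Y)=4l+1$, then $\mathcal Y$ has width $3$ and contains no $2\times2$ block. Its elements of rank at most one form an irreducible set that spans $\mathcal Y$. For each nonzero $y$ in its column span, the elements $y\gamma\in\mathcal Y$ form a plane.*

*(c) If $d=2$, $l=3$ and $\mathbf R(\mathcal Y)\le8$, then $\mathcal Y$ is spanned by rank-one matrices.*

*Proof.* Regard $\mathcal Y$ as a subspace of $\mathbb F^{2\times k}$, where $k$ is its width. If $\dim\mathcal Yh=1$ for some $h$, then (S1) lowers $d$ by one and gains $l$. Otherwise $\mathcal Yh=\mathbb F^2$ for all $h\ne0$, and we call $\mathcal Y$ *$1$-generic*.

Suppose that $\mathcal Y$ is $1$-generic. For each nonzero row $\chi$, the map $Y\mapsto\chi Y$ sends $\mathcal Y$ onto $\mathbb F^{1\times k}$. The kernels form a vector bundle of rank $d-k$ over $\mathbb P^1$. Their union, the set of elements of rank at most one, is therefore irreducible.

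This union spans $\mathcal Y$. Indeed, a linear form vanishing on it equals $Y\mapsto\chi Yh(\chi)$ for a unique $h(\chi)$. The function $h$ is regular on $\mathbb F^2\setminus\{0\}$ and homogeneous of degree $-1$, so it is zero. In particular $k<d\le2k$.

Consequently a general rank-one $Y_1\in\mathcal Y$ is nonzero on every term of an optimal decomposition. The form $\operatorname{tr}(XY_1Z)$ has rank $l$, while the $u_i$ and $w_i$ have ranks at least $2l$ and $kl$. Sylvester's inequality gives $\mathbf R(\mathcal Y)\ge(k+1)l$.

We now go through the values of $d$.

- For $d\le4$, induction gives $\mathbf R(\mathcal Y)\ge dl$, except when $d=4$ and $k=2$. That case is the $2\times2$ block, covered by (1).
- For $d=5$, a space that is not $1$-generic has rank at least $4l+2$, by (S1). So does a $1$-generic space with $k=4$. A $1$-generic space with $k=3$ contains no $2\times2$ block, so (S2) and (a) give $4l+1$. This also proves (b).
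- For $d=6$ we obtain $5l$: from (S1), from the $1$-generic bound when $k=4$, or from (1) when $k=3$.
- For $l=3$, the last two entries follow from (1) and (S3). For $l=4$ they follow from (S2) and (S1).

Part (c) is a case of the known rank formula for pencils [7]; we give the argument. Flattening gives $k\le2$. If $\mathcal Y$ is not spanned by rank-one matrices, it is equivalent to $\{\left(\begin{smallmatrix}p&q\\0&p\end{smallmatrix}\right)\}$. The tensor is then $p\,z_1x_1+q\,z_2x_1+p\,z_2x_2$, where the $x_j$ are the columns of $X$ and the $z_j$ are the rows of $Z$. Substituting for $x_2$ and then for $z_1$ removes six terms. Setting $p=0$ leaves a tensor of rank $3$. So the rank is at least $9$. ∎

**Lemma 7 (Tight decompositions).** *Over any field, let $\mathcal Y\subseteq\mathbb F^{2\times k}$ have dimension $k$, width $k$, and a decomposition with $kl$ terms. Then $\mathcal Y=\bigoplus_j\mathcal Y_j$, where $\mathcal Y_j\subseteq y_j\mathbb F^{1\times k}$ and the supports of the $\mathcal Y_j$ are disjoint, of sizes $l\dim\mathcal Y_j$.*

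*Proof.* The $w_i$ form a basis of the dual of $\mathbb F^{k\times l}$. The dual basis $(Z_i)$ satisfies $YZ_i=v_i(Y)M_i$ for fixed matrices $M_i\ne0$. Choose $k$ independent columns $h_1,\dots,h_k$ among the columns of the $Z_i$. Then $Yh_j=\ell_j(Y)y_j$ for linear forms $\ell_j$ and vectors $y_j$.

The $\ell_j$ form a basis of $\mathcal Y^*$, and the dual basis consists of rank-one matrices. Group them by column space. If $v_i$ is nonzero on a group, then $M_i$ has the column space of that group. So the supports of the groups are disjoint. By flattening, each support has size at least $l$ times the dimension of the group, and these bounds add up to $kl$. ∎

## 5 Decompositions without partners

Let $m=3$. Call $y\in\mathbb F^3$ *special* if $y\gamma\in B$ is minimal for some $\gamma$. By Lemma 1(b), there are finitely many special vectors up to scalars.

**Lemma 8.** *Suppose that no rank-one matrix in $A$ has a partner. If $y\ne0$ is not special, $X\ne0$ and $Xy=0$, then $u(X)v(y\gamma)\ne0$ for all $\gamma\ne0$.*

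*Proof.* Otherwise $X$ has a minimal partner $y^*\gamma^*$. Then $X$ kills the independent vectors $y$ and $y^*$. So it has rank one and has a partner. ∎

**Proposition 1.** *Let $n\ge3$. If no rank-one matrix in $A$ has a partner in a decomposition of $\langle3,3,n\rangle$, then $r\ge5n+6$.*

*Proof.* Suppose not. Splitting terms, we may assume $r=5n+5$. By Lemma 2, every rank-one matrix in $A$ has at most five zeros.

**Step 1: a five-dimensional subspace.** The rank-one matrices form the Segre variety in $\mathbb P^8$, of dimension $4$ and degree $6$. Suppose that $j<4$ of the hyperplanes $u_i=0$ cut it down to pure dimension $4-j$. By Bézout's theorem there are at most six components. Each component lies in at most one further hyperplane. Otherwise, intersecting it with $4-j$ more would give a point with six zeros. So some further hyperplane contains no component.

We thus obtain a set $J$ of four terms whose common kernel $S\subset A$ has dimension $5$ and contains a finite, nonzero number of rank-one matrices up to scalars. Call them $X_j=x_j\varphi_j$, for $j=1,2,\dots$. Put $S_y=\{X\in S:Xy=0\}$.

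**Step 2: a plane of vectors $y$.** We claim that $Sy=\mathbb F^3$ for all but finitely many $y$, up to scalars. If $Sy\ne\mathbb F^3$, then $S_y$ has dimension at least $3$ in a $3\times2$ block. There the rank-one matrices have codimension $2$. So $S_y$ contains some $X_j$, and $y\in\ker\varphi_j$.

Suppose that one plane $\ker\varphi_j$ contains three pairwise independent such vectors. We may scale them to be $y_1,y_2,y_1+y_2$. Restriction to $\ker\varphi_j$ has kernel $\mathbb FX_j$ on $S$. Its image thus has codimension $2$ in $\operatorname{Hom}(\ker\varphi_j,\mathbb F^3)$.

This image is annihilated by three nonzero forms $\psi_1Xy_1$, $\psi_2Xy_2$ and $\psi_3X(y_1+y_2)$. They are linearly dependent, which forces $\psi_1,\psi_2,\psi_3$ to be proportional. Hence $\psi_1X\in\mathbb F\varphi_j$ for all $X\in S$. Then $\{X\in S:\psi_1X=0\}$ has dimension at least $4$ in a $2\times3$ block. It contains infinitely many non-proportional rank-one matrices, a contradiction. This proves the claim.

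Choose a plane $\Lambda\subset\mathbb F^3$, different from every $\ker\varphi_j$, whose nonzero vectors are not special and satisfy $Sy=\mathbb F^3$. Restriction to $\Lambda$ maps $S$ isomorphically onto a hyperplane of $\operatorname{Hom}(\Lambda,\mathbb F^3)$. Its equation has rank two, since $Sy=\mathbb F^3$ on $\Lambda\setminus\{0\}$. In suitable bases, it says that the entries $(1,2)$ and $(2,1)$ are equal.

For $y=(s,t)^\top\in\Lambda$, let $X',X''\in S$ be the matrices with restrictions
$$(0,0,1)^\top(t,-s)\qquad\text{and}\qquad(t,-s,0)^\top(t,-s).$$
They are homogeneous of degrees $1$ and $2$ in $(s,t)$. They form a basis of $S_y$ for every $(s,t)\neq0$.

**Step 3: two linear conditions.** Let $K$ be the space of vectors in $\ker W$ that vanish on $J$. Since $X_1$ has no partners, $\dim K=2n+1$ and $\dim H(X_1)=2n$. Fix a linear map $\Theta\colon\mathbb F^\Omega\to\{Y:\varphi_1Y=0\}$ with $\Theta(u(X_1)v(Y))=Y$ whenever $\varphi_1Y=0$. For a row $\gamma\in\mathbb F^{1\times n}$, put
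$$\xi'=u(X')v(y\gamma),\quad\xi''=u(X'')v(y\gamma),\quad Y'=\Theta\xi',\quad Y''=\Theta\xi''.$$
Both $\xi'$ and $\xi''$ lie in $K$. We impose two linear conditions on $\gamma$.

- If $X_1$ has no zero outside $J$, we require $\xi'\in H(X_1)$ and $\xi''\in H(X_1)$.
- If $X_1$ has a fifth zero $i$, then $H(X_1)=K(X_1)$. We require $v_i(y\gamma)=0$ and $u_i(X'')v_i(Y')=u_i(X')v_i(Y'')$.

In both cases, using Lemma 4, the conditions imply
$$\xi'=u(X_1)v(Y'),\qquad\xi''=u(X_1)v(Y''),\qquad X''Y'=X'Y''.\tag{3}$$
Each condition is homogeneous in $(s,t)$. Since $n\ge3$, they have a nonzero solution $\gamma(s,t)$ whose entries are binary forms of a common degree. Dividing by the greatest common divisor, we may assume $\gamma(s,t)\ne0$ for all $(s,t)\ne0$.

Now $Y'$ and $Y''$ are homogeneous in $(s,t)$, and $\deg Y''=\deg Y'+1$. By (3) and Lemma 8, they are linearly independent at every $(s,t)\ne0$.

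**Step 4: parity.** For general $(s,t)$, the vector $y$ lies in no $\ker\varphi_j$. Every nonzero element of $S_y$ then has rank two and is injective on $\ker\varphi_1$.

For such $(s,t)$, the solutions $(p,q)\in(\ker\varphi_1)^2$ of $X''p=X'q$ form a space of dimension at most $1$. Indeed, $q$ is determined by $p$. If every $p$ occurred, then $X''=X'T$ on $\ker\varphi_1$ for some endomorphism $T$. An eigenvector of $T$ would then be killed by some $X''-\lambda X'$.

Write the columns of $Y'$ and $Y''$ in a basis of $\ker\varphi_1$. By (3), the $4\times n$ matrix obtained by stacking them has rank one over $\mathbb F(s,t)$. By Gauss's lemma,
$$Y'=p\,\delta,\qquad Y''=q\,\delta,$$
where $\delta$ is a row of forms without common factor, and $p,q$ are pairs of forms of degrees $e$ and $e+1$ for some $e\ge0$.

The form $\det(p,q)$ is homogeneous of odd degree $2e+1$, so it vanishes at some $(s,t)\ne0$. There $Y'$ and $Y''$ are dependent, a contradiction. ∎

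## 6 The format $\langle3,3,3\rangle$

Suppose that $l=m=n=3$ and $r=20$. We will show that no rank-one matrix has a partner, which contradicts Proposition 1. For minimal $X$, Lemma 2 and (S4) give
$$\max\{\mathbf R(B(X)),\mathbf R(C(X))\}+2\ \le\ z(X)=5+b+c-\sigma(X).\tag{4}$$
For any rank-one $X$, Lemma 6 gives $\mathbf R(B(X))\ge2b+3$ when $b\ge3$.

### 6.1 Rulings and atoms

**Lemma 9.** *A ruling has a support of size at least $13$. A plane inside a ruling has a support of size at least $10$.*

*Proof.* Let $N=\mathbb F^3\varphi$ have support size $s\le12$, and take $X\in N$ with this support. A partner of $X$ annihilates all of $N$, so $c=0$. Lemma 2 gives $b\ge15-s\ge3$. Since $B(X)$ is supported on $20-s$ terms, $20-s\ge2(15-s)+3$. Hence $s\ge13$, a contradiction.

Now let a plane in $N$ have support size $s\le9$, and take $X$ in it with this support. Then $C(X)$ annihilates the plane, so it lies in a ruling. Thus $c\le3$ and $b\ge15-s-c\ge3$. By the first part, some $u_i$ outside $\operatorname{supp}X$ is nonzero on $N$. Lemma 3 gives $19-s\ge2(15-s-c)+3$, that is, $s\ge14-2c$. Hence $c=3$ and $s\ge8$. But then $C(X)$ is a ruling supported on at most $12$ terms. ∎

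An *atom* is a rank-one matrix of weight $3$, the least weight that Lemma 2 allows. If $X=x\varphi$ is an atom, then $b=c=6$. On its three terms, the $v_i$ are therefore independent forms in $\varphi Y$, and the $w_i$ are independent forms in $Zx$. In particular these $v_i$ and $w_i$, viewed as matrices, have rank one.

**Lemma 10.** *(a) Non-proportional atoms of the same space lie on no common ruling and have disjoint supports. (b) Atoms of different spaces share exactly one term.*

*Proof.* (a) Two atoms on one ruling would span a plane supported on at most six terms, contrary to Lemma 9. If $x\varphi$ and $x'\varphi'$ share a term, its $v_i$ is a form in both $\varphi Y$ and $\varphi'Y$. Then $\varphi$ and $\varphi'$ are proportional.

(b) Let the atoms be $x\varphi\in A$ and $y\gamma\in B$. On a shared term, $w_i$ is a multiple of $\gamma Zx$. So at most one term is shared.

Suppose that none is. The $2\times2$ block $\{Z:Zx=0,\ \gamma Z=0\}$ is supported on the other $14$ terms. It is annihilated by the rulings $N=x\mathbb F^{1\times3}\subset A$ and $N'=\mathbb F^3\gamma\subset B$. Two of the $14$ forms $u_i$ are independent on $N$, since otherwise a plane in $N$ is supported on six terms. Two of the remaining $12$ forms $v_i$ are independent on $N'$, since otherwise a plane in $N'$ is supported on eight terms. Lemma 3 now gives $\mathbf R(\langle2,3,2\rangle)\le10$, contrary to (1). ∎

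### 6.2 The minimal matrices

**Proposition 2.** *If $X$ is minimal and not an atom, then $b,c\le2$. Moreover, if $b\ge c$ then $B(X)$ is spanned by atoms.*

*Proof.* By symmetry assume $b\ge c$. Write $X=x\varphi$, $N=\mathbb F^3\varphi$ and $\mathcal Y=B(X)$. If $b\ge3$, then (4) forces
$$\mathbf R(\mathcal Y)=2b+3,\qquad z(X)=2b+5,\qquad|X|=15-2b.$$
The case $b=6$ is an atom. For $b=3,4,5$, fix two zeros of $X$ whose forms $u_i$ are independent on $N$. Removing them by Lemma 3 leaves an optimal decomposition for $\mathcal Y$.

**The case $b\in\{3,4\}$ with width at most $2$.** Here $\mathcal Y$ annihilates a ruling $N'\subset C$. No further term can be removed by Lemma 3. So $N'$ is supported on $|X|+2\le11$ terms, contrary to Lemma 9. By Lemma 6(a), this excludes $b=4$ entirely.

**The case $b=5$.** Now $z(X)=15$, and Lemma 6(b) applies. The rank-one matrices $Y_1\in\mathcal Y$ with $\operatorname{supp}Y_1=\operatorname{supp}\mathcal Y$ span $\mathcal Y$. Take one of them, and write $|Y_1|=15-e$.

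A partner of $Y_1$ annihilates $\mathcal Y$. Hence $C(Y_1)=0$ and $A(Y_1)\subseteq N$. Lemma 1(a) gives $\dim A(Y_1)\le1+e$. Thus $\sigma(Y_1)\le1$, and Lemma 5 applies.

Choose $X'\in N$ with $\operatorname{supp}X'=\operatorname{supp}N$, and put
$$P=u(X')v(\mathcal Y),\qquad Q=u(N)v(Y_1).$$
The space $B(X')$ is supported on at most seven terms by Lemma 9, so its dimension is at most $2$. Hence $\dim P\ge3$. Also $\dim Q\le2$, since $u(X)v(Y_1)=0$. Lemma 5 therefore forces $\dim P=3$, $\dim Q=2$ and $Q\subset P$.

Varying $Y_1$, we obtain $u(N)v(\mathcal Y)\subseteq P$. Moreover, $\dim Q=2$ means that the $u_i$ on $\operatorname{supp}\mathcal Y$ have rank $2$ on $N$. Lemma 3 then gives $|\operatorname{supp}\mathcal Y|\ge15$, so $e=0$.

Let $T=\operatorname{supp}N\setminus\operatorname{supp}X$. By Lemma 9, $|T|\ge8$. Partition $T$ into classes $T_j$ on which the forms $u_i|_N$ are proportional. There are at least two classes.

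Complete $X,X'$ to a basis of $N$ by $X''$. On $T$, the ratio $u(X'')/u(X')$ has exactly the $T_j$ as its level sets. Multiplication by this ratio preserves $P$. So $P$ is the direct sum of its projections to the classes. The ranks $\rho_j$ of $(v_i)_{i\in T_j}$ on $\mathcal Y$ therefore sum to $3$. They are positive because $e=0$.

The subspace of $\mathcal Y$ that vanishes on $T_j$ has dimension $5-\rho_j$. It is computed by $15-|T_j|$ terms, and Lemma 3 removes one of these, taken from another class. By Lemma 6, its rank is at least $12$ if $\rho_j=1$, and at least $9$ if $\rho_j=2$. So $|T_j|\le2$ or $|T_j|\le5$, respectively. Summing gives $|T|\le7$, a contradiction.

At this point we know that every minimal matrix is an atom or has weight at least $9$. Consequently:

> (†) The support of a rank-one matrix of weight at most $8$ contains the support of an atom of the same space.

**The case $b=3$ with width $3$.** Apply Lemma 7 to the nine-term decomposition for $\mathcal Y$. In the original decomposition, a summand of dimension $2$ or $3$ would be supported on at most $8$ or $11$ terms, respectively. Lemma 9 excludes both. So $\mathcal Y$ has a basis $Y_1,Y_2,Y_3$ of rank-one matrices whose supports among the nine terms are disjoint triples.

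Each $Y_j$ has weight at most $5$. The atom provided by (†) lies in $B(X)=\mathcal Y$ and vanishes on the other two triples, so it is a multiple of $Y_j$. Thus $\mathcal Y$ is supported on the nine terms alone. By Lemma 3, their forms $u_i$ vanish on $N$. So $N$ is supported on $11$ terms, contrary to Lemma 9.

**The cases $b=1,2$.** By (4), $z(X)\le5+2b$ and $\mathbf R(\mathcal Y)\le3+2b$. If $b=1$, then $\mathcal Y$ is spanned by a rank-one matrix of weight at most $7$. The atom provided by (†) lies in $\mathcal Y$ and spans it.

If $b=2$, then $\mathcal Y$ is spanned by two rank-one matrices, by Lemma 6(c). Its support has size $s\le9$, so it lies in no ruling. Let $Y$ be either of the two generators.

Suppose that $\operatorname{supp}Y=\operatorname{supp}\mathcal Y$. Then $A(Y)$ and $C(Y)$ annihilate $\mathcal Y$, so each lies in a ruling. By Lemma 2 their dimensions sum to at least $15-s\ge6$. Hence $s=9$, and $A(Y)$ is a ruling supported on at most $11$ terms. This contradicts Lemma 9.

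So $Y$ has a zero in $\operatorname{supp}\mathcal Y$, and $|Y|\le8$. The atom provided by (†) lies in the plane $\mathcal Y$ and has the same zero. It is therefore a multiple of $Y$. ∎

### 6.3 Excluding atoms

**Proposition 3.** *There are no atoms.*

*Proof.* Suppose that $X_0=x\varphi$ is an atom. Put $S_0=\operatorname{supp}X_0$ and $N=\mathbb F^3\varphi$.

We first find a set $J$ of three terms whose $v_i$ have matrix rank at least $2$, using the split flattening of S. Yang et al. [21]. Arrange the coefficient of $X_{\alpha\beta}Y_{\beta'\kappa}Z_{\kappa'\alpha'}$ in row $(\alpha,\beta,\kappa)$ and column $(\alpha',\beta',\kappa')$ of a $27\times27$ matrix. The tensor gives the identity matrix, and term $i$ gives a matrix of rank $\operatorname{rank}v_i$. Hence $\sum_i\operatorname{rank}v_i\ge27$. With $20$ terms, at least four $v_i$ have rank at least $2$. The resulting set $J$ avoids the support of every atom of $A$ or $C$.

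Let $\mathcal Y\subset B$ be the subspace that vanishes on $S_0\cup J$. It has codimension at most $3$ in the $2\times3$ block $\{Y:\varphi Y=0\}$. So it contains a rank-one matrix, and hence a minimal one.

Let $Y_1$ be any minimal matrix in $\mathcal Y$. It is not an atom, by Lemma 10(b). Put $a=\dim A(Y_1)\ge1$ and $c=\dim C(Y_1)$. Then $a,c\le2$ and $z(Y_1)\le5+a+c$. Proposition 2 and Lemma 10 exclude three cases.

- If $a=2$, two atoms of $A$ and the set $J$ give nine zeros of $Y_1$. So $c=2$ and $z(Y_1)=9$. An atom in $C(Y_1)$ meets each of those two atoms in one term, and its third term is a tenth zero.
- If $a=1$ and $c=2$, two atoms of $C$ and the set $J$ give nine zeros. At most eight are allowed.
- If $a=c=1$, then $X_0$, an atom of $C$ and the set $J$ give eight zeros. At most seven are allowed.

So $a=1$ and $c=0$. Therefore **every minimal matrix in $\mathcal Y$ has exactly the six zeros $S_0\cup J$**, and has $\sigma=0$.

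Fix one such $Y_1=y\gamma$. Then $\operatorname{supp}Y_1=\operatorname{supp}\mathcal Y$, and $\mathcal Y\cap y\mathbb F^{1\times3}=\mathbb FY_1$ by Lemma 1(a). Since $\dim\mathcal Y\ge3$, Lemma 5 gives
$$u(X)v(\mathcal Y)\subseteq u(N)v(Y_1)\qquad\text{for all }X\in N.$$
The right side has dimension at most $2$, as $u(X_0)v(Y_1)=0$.

By Lemma 9 there is a term $i\in\operatorname{supp}N\cap\operatorname{supp}Y_1$. Choose a nonzero $X\in N$ that vanishes at $i$ and at one term of $S_0$. The space $u(X)v(\mathcal Y)$ vanishes at $i$, while $u(N)v(Y_1)$ does not. So it has dimension at most $1$, and $\mathcal Y$ contains a plane $\mathcal Y_2\subseteq B(X)$.

Let $X^*=x^*\varphi^*$ be minimal with support inside $\operatorname{supp}X$. It is not a multiple of $X_0$, and $\mathcal Y_2\subseteq B(X^*)$.

If $X^*$ is not an atom, then $\mathcal Y_2=B(X^*)$ is spanned by atoms, by Proposition 2. They avoid $S_0$, contrary to Lemma 10(b).

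If $X^*$ is an atom, then $\varphi^*$ and $\varphi$ are independent by Lemma 10(a). So $\mathcal Y_2$ lies in the ruling $\{Y:\varphi Y=\varphi^*Y=0\}$. Some rank-one element of $\mathcal Y_2$ then has a seventh zero, and so does some minimal matrix in $\mathcal Y$. This is again a contradiction. ∎

By Propositions 2 and 3, no minimal matrix has a partner. Hence no rank-one matrix has one, and Proposition 1 gives $r\ge21$. This proves the first bound of Theorem 1.

## 7 The larger formats

### 7.1 The format $\langle3,3,4\rangle$

Suppose that $(l,m,n)=(3,3,4)$ and $r=24$. We first show that every rank-one matrix in $B$ has weight at least $9$.

Let $Y=y\gamma$ be minimal with $|Y|\le8$. Let $e$ be the codimension of $A(Y)$ in the $3\times2$ block $\{X:Xy=0\}$. Let $e'$ be the codimension of $C(Y)$ in the $3\times3$ block $\{Z:\gamma Z=0\}$. Lemma 2, (S3), (S4) and the bound $21$ give
$$3+e+e'\le|Y|\le1+3e',\qquad|Y|\le21-\mathbf R(A(Y)).$$
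Here $A(Y)$ has multiplicity $4$. The first chain gives $e\le2e'-2$ and $e+e'\le5$, so $e\le2$. We use Lemma 6 in each case.

- If $e=0$, then $|Y|\le1$, which is impossible.
- If $e=1$, then $|Y|\le4$. But $e'\ge2$ gives $|Y|\ge6$.
- If $e=2$, then $e'\ge2$ gives $|Y|\ge7$. So $|Y|=7$, $\mathbf R(A(Y))=14$, and $A(Y)$ is a $2\times2$ block. It is annihilated by a four-dimensional ruling of $C$. Since (S4) is tight, Lemma 3 shows that this ruling is supported on $|Y|+3=10$ terms. Flattening requires $12$.

Now let $X\in A$ be minimal. By transposition assume $b\ge c$. Lemma 2 and (S4) give
$$\mathbf R(B(X))+2\le z(X)\le4+2b.$$
By Lemma 6, $b\le2$. If $b\ge1$, then $B(X)$ contains a rank-one matrix of weight at most $8$, which we have just excluded. So no rank-one matrix in $A$ has a partner. Proposition 1 gives $r\ge26$, a contradiction. This proves the second bound.

### 7.2 The format $\langle3,4,4\rangle$

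Take $(l,m,n)=(4,3,4)$, so that transposition exchanges $A$ and $B$. For rank-one $X\in A$, the space $B(X)$ lies in a $2\times4$ block and has multiplicity $4$. The space $\mathcal Z=C(X)$ lies in a $4\times3$ block and has multiplicity $3$. We need three estimates for $\mathcal Z$:
$$\mathbf R(\mathcal Z)\ge c+6\ \ (c\ge3),\qquad\mathbf R(\mathcal Z)\ge c+8\ \ (c\ge7),\qquad\mathbf R(\mathcal Z)\ge3c-11.\tag{5}$$

For the first, (S2) reduces us to $c=3$. There, flattening gives $9$ unless $\mathcal Z$ lies in a $2\times2$ block, and in that case Lemma 6 applies.

For the second, if $\mathcal Z$ lies in a $3\times3$ block, use (S3) and the bound $21$. Otherwise its columns span $\mathbb F^4$. In an optimal decomposition choose $c$ forms $w_i$ that are a basis of $\mathcal Z^*$. Some four elements of the dual basis have columns spanning $\mathbb F^4$. Restricting to their span kills $c-4$ terms and leaves rank at least $12$, by flattening. This last argument works for every $c\ge4$.

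The third estimate is (S3) with the bound $25$.

For minimal $X$, Lemma 2 and (S4) give $z(X)\le r-24+b+c$ and
$$c\ge\mathbf R(B(X))-b-(r-27),\qquad b\ge\mathbf R(C(X))-c-(r-26).\tag{6}$$
Suppose that $r=29$. Lemma 6, (5) and (6) yield
$$c\ge3\Rightarrow b\ge3\Rightarrow c\ge7\Rightarrow b\ge5\Rightarrow c\ge10\Rightarrow b\ge6\Rightarrow c\ge12\Rightarrow b\ge10.$$
Since $b\le8$, we get $c\le2$. As $b\ge2$ implies $c\ge4$, also $b\le1$. Thus $z(X)\le8$. Every rank-one matrix in $A$, and by symmetry in $B$, therefore has weight at least $21$.

If $b=1$, then (S4) gives $\mathbf R(B(X))\le5$. So $B(X)$ is spanned by a rank-one matrix of weight at most $8$, which is impossible. Hence $b=0$, and (6) gives $c\le1$.

If $c=1$, then $z(X)\le6$, and $C(X)$ is spanned by a rank-one matrix $h\psi$. This matrix annihilates the $3\times3$ block $\{X':\psi X'=0\}$. By Lemma 3, the $u_i$ at the zeros of $X$ have rank at most $3$ on this block. So a six-dimensional subspace of the block is supported within $\operatorname{supp}X$. It contains infinitely many non-proportional rank-one matrices, contrary to Lemma 1(b).

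Thus no rank-one matrix in $A$ has a partner, and each has at most five zeros. The rank-one matrices form a projective variety of dimension $5$, so some $X_1=x_1\varphi_1$ has exactly five zeros. Then $H(X_1)=K(X_1)$.

Let $S\subset A$ be the subspace vanishing on those five terms, so $\dim S\ge7$. It contains finitely many rank-one matrices up to scalars, since none has a sixth zero. Choose $y$ that is not special and is killed by none of them. Then $S_y=\{X\in S:Xy=0\}$ has dimension at least $3$.

Fix $\gamma\ne0$. For $X\in S_y$, the vector $u(X)v(y\gamma)$ lies in $K(X_1)$. So it equals $u(X_1)v(\theta(X))$ for a linear map $\theta$ with $\varphi_1\theta(X)=0$. By Lemma 8, $\theta\ne0$. By Lemma 4, $X\theta(X')=X'\theta(X)$ for all $X,X'\in S_y$.

Some column of $\theta$ is a nonzero linear map $\theta_0\colon S_y\to\ker\varphi_1$. Since $\dim S_y\ge3$, there is a nonzero $X$ in its kernel. Take $X'$ with $\theta_0(X')\ne0$. Then $X$ kills the independent vectors $y$ and $\theta_0(X')$. So $X$ has rank one, contrary to the choice of $y$. This completes the proof of Theorem 1. ∎

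### 7.3 The format $\langle3,4,4\rangle$ over $\mathbb F_2$

Keep the format $(4,3,4)$, now over $\mathbb F_2$, and suppose that $r=30$. Lemmas 1(a), 2, 3 and 7 and facts (S1)–(S4) hold over any field. Rank lower bounds over the algebraic closure remain valid over $\mathbb F_2$.

By (2) and (S1), $\mathbf R_{\mathbb F_2}(\langle3,3,4\rangle)\ge26$. With $23$ and $26$ in place of $21$ and $25$, the proof of (5) gives
$$\mathbf R(\mathcal Z)\ge c+8\ \ (c\ge6),\qquad\mathbf R(\mathcal Z)\ge3c-10.$$

Let $X$ have the least weight among all rank-one matrices of $A$ and $B$. By symmetry assume $X\in A$. Averaging over a four-dimensional ruling gives $|X|\le30\cdot8/15=16$. So $b+c\ge8$ by Lemma 2. Now (6) gives
$$b\ge3\Rightarrow c\ge6\Rightarrow b\ge4,\qquad c\ge10\Rightarrow b\ge6\Rightarrow c\ge11\Rightarrow b\ge8\Rightarrow c\ge13 .$$
Since $c\le12$, we conclude that $b\in\{4,5\}$ and $c\le9$. Hence $z(X)\le15+b$. Put $\mathcal Y=B(X)$, and remove three zeros of $X$ by Lemma 3, as in (S4).

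Suppose first that $\mathcal Y$ is a $2\times2$ block. It annihilates a $2\times4$ block $N'\subset C$, which has multiplicity $3$. Let $k$ be the rank on $N'$ of the $w_i$ at the remaining zeros of $X$. Lemma 3 gives $17+k\le z(X)\le19$, so $k\le2$. A subspace of $N'$ of dimension $8-k$ is supported on $|X|+3\le16-k$ terms. By Lemma 6 it needs at least $19-2k$ terms, a contradiction.

So $\mathcal Y$ is not a $2\times2$ block, and Lemma 6 gives $\mathbf R(\mathcal Y)\ge12+b$. Therefore (S4) is tight, $\mathbf R(\mathcal Y)=12+b$ and $|X|=15-b$.

Suppose next that $\mathcal Yh=0$ for some $h\ne0$. By Lemma 3, the ruling $h\mathbb F^{1\times4}$ is supported on $s\le|X|+3\le14$ terms. Over the algebraic closure, choose $Z$ in this ruling with the same support. Then $A(Z)=0$. By Lemma 2, $B(Z)$ has codimension at most $s-12$ in the $3\times3$ block $\{Y:Yh=0\}$. Theorem 1 and (S3) give $30-s\ge25-4(s-12)$. So $s\ge15$, a contradiction.

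Thus $\mathcal Y$ has width $4$. By Lemma 6(b), $b=4$ and $|X|=11$. Apply Lemma 7 to the $16$-term decomposition for $\mathcal Y$. A summand of dimension $e\le4$ lies in a ruling and is supported on at most $4e+3$ of the original terms. The average weight of its nonzero elements is at most
$$(4e+3)\,\frac{2^{e-1}}{2^e-1}<11 .$$
This contradicts the choice of $X$ and proves Theorem 2. ∎
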